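\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\cH{\mathcal H}
\def\cL{\mathcal L}
\def\cA{\mathcal A}
\def\cR{\mathcal R}
\def\e{\varepsilon}
\def\d{\delta}
\def\l{\lambda}
\def\s{\sigma}
\def\n{\nabla}
\def\p{\partial}
\DeclareMathOperator{\dvg}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Multiplicity one for the parabolic Bernoulli problem]{Multiplicity one and generic partial regularity for the parabolic Bernoulli problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The parabolic Bernoulli problem arises as the high activation energy limit of a flame model. Caffarelli and V\'azquez proved that the limit is a weak solution when the positivity set recedes. For general data, Weiss derived an equation with two further terms: a measure on two-plane points and a measure on degenerate points. Kriventsov and Weiss removed the second term in the stationary case, where the first can be nonzero.

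We show that both terms vanish for the maximal limit, in every dimension and for every nonnegative, compactly supported Lipschitz initial datum. Every such datum therefore has a global weak solution. Along a natural monotone family of data, and outside a set of parameters of Hausdorff dimension zero, we obtain more: the limit is unique, has no degenerate points, and is a classical solution outside a closed set of parabolic dimension at most $n-1$. This bound is sharp. The main tool is an instability estimate at points of highest density.
\end{abstract}
\maketitle

\section{Introduction}

The time-dependent one-phase Bernoulli problem is a basic model of flame propagation. It asks for a function $u\ge0$ on $\R^n\times[0,\infty)$, with given initial values $u_0$, such that
\[
u_t=\Delta u\ \text{ in }\{u>0\},\qquad |\n u|=1\ \text{ on }\Gamma:=\p\{u>0\}\cap\{t>0\}.
\]
Fronts collide and regions burn out, so classical solutions do not last. Global candidates are obtained by letting $\e\to0$ in
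\begin{equation}\label{eps}
\Delta u-u_t=\e^{-1}\beta(u/\e),
\end{equation}
where $\beta$ is Lipschitz, positive on $(0,1)$, zero elsewhere, and $\int\beta=\frac12$. The question is whether such a limit solves the problem. In weak form this means
\begin{equation}\label{weak}
\iint u(\eta_t+\Delta\eta)+\int u_0\,\eta(\cdot,0)=\int_0^\infty\!\!\int_{\p^*\{u(\cdot,t)>0\}}\eta\,d\cH^{n-1}dt
\qquad\text{for all }\eta\in C_c^\infty(\R^{n+1}),
\end{equation}
where $\p^*$ denotes the reduced boundary.

Caffarelli and V\'azquez \cite{CV} obtained weak solutions for a class of superharmonic data, whose positivity sets recede. Viscosity solutions and comparison were studied by Kim \cite{K}, and limits need not be unique \cite{PY}. For general data the main result is, roughly, the following.

\begin{theorem}[Weiss \cite{W}]
For every limit $u$ of \eqref{eps} and almost every $t$,
\[
\Delta u-u_t=\cH^{n-1}\llcorner R(t)+2\theta\,\cH^{n-1}\llcorner\Sigma_{**}(t)+\mu_z(t).
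\]
Here $u$ blows up to a half-plane solution $(x\cdot\nu)_+$ on $R(t)$ and to a two-plane solution $\theta|x\cdot\nu|$, $\theta>0$, on $\Sigma_{**}(t)$. The measure $\mu_z(t)$ is concentrated on the degenerate points, where the blow-up vanishes.
\end{theorem}

Andersson and Weiss \cite{AW} proved regularity near half-plane points. For time-independent solutions, Kriventsov and Weiss \cite{KW} proved that $\mu_z=0$ and that the free boundary is rectifiable with locally finite measure. Their examples show that the two-plane term, which they compare to multiplicity two for minimal surfaces, cannot be dropped in that setting. More recently, Liu, Munoz and Zhao \cite{LMZ} analyzed first singularities of classical flows under a Type I assumption. Abedin, Feldman and Stinson \cite{AFS} excluded two-plane points for stationary largest subsolutions in the plane. As far as we know, neither the solvability of \eqref{weak} for general data nor a sharp bound on the singular set for generic data was known.

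Fix $n\ge1$ and a Lipschitz function $\phi:\R^n\to\R$ with $\phi(x)\to-\infty$ as $|x|\to\infty$. We consider the data $(\phi+\l)_+$, $\l\in\R$. Every compactly supported Lipschitz $u_0\ge0$ occurs: if $u_0\not\equiv0$, take $\phi=u_0-\operatorname{dist}(\cdot,\{u_0>0\})$ and $\l=0$. A \emph{limit at level $\l$} is a locally uniform limit of bounded solutions of \eqref{eps} with $\e_j\to0$ and data $(\phi+\l_j)_+$, where $\l_j\to\l$.

We call a point of $\Gamma$ \emph{regular} if $u$ is a classical solution near it, in the following sense. After a rotation, $\{u>0\}=\{x_n>h(x',t)\}$ with $h$ and $\n h$ H\"older continuous, and $\n u$ extends continuously from $\{u>0\}$ to $\Gamma$, where $|\n u|=1$. The other points of $\Gamma$ are \emph{singular}. They form a relatively closed set.

\begin{theorem}\label{main1}
For every $\l\in\R$ the following hold.
\begin{enumerate}
\item[(i)] There is a largest limit $u^\l$ at level $\l$, and it does not depend on $\beta$. For all but countably many $\l$ it is the only limit.
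\item[(ii)] The function $u^\l$ satisfies \eqref{weak} with $u_0=(\phi+\l)_+$. For almost every $t$, the set $\{u^\l(\cdot,t)>0\}$ has finite perimeter and $\cH^{n-1}$-almost every point of its reduced boundary is regular.
\end{enumerate}
\end{theorem}

Thus both additional terms in Weiss's formula vanish for $u^\l$. For generic data we control the whole topological free boundary. Dimensions in space-time are parabolic, so that a regular free boundary has dimension $n+1$.

\begin{theorem}\label{main2}
There is a set $\mathcal N\subset\R$ of Hausdorff dimension zero such that, for $\l\notin\mathcal N$, the function $u^\l$ is the only limit at level $\l$ and has the following properties.
\begin{enumerate}
\item[(i)] Its singular set has parabolic Hausdorff dimension at most $n-1$.
\item[(ii)] No tangent flow at a point of $\Gamma$ vanishes identically for $t<0$.
\item[(iii)] If a tangent flow equals $\theta|x\cdot\nu|$ for $t<0$, with $\theta>0$, then $\theta=1$ and the tangent flow is positive and caloric for $t>0$.
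\end{enumerate}
\end{theorem}

The bound in (i) can be attained for a whole interval of $\l$ (Remark \ref{sharp}). When $n\le2$, it implies that the free boundary has no singular point at almost every time. Part (iii) says that the only two-plane points are collisions with unit slope, after which the two sides merge at once. We do not know whether (i) holds for every $\l$.

Both theorems rest on an instability estimate, Proposition \ref{instab}. At the level of \eqref{eps}, the derivative $w=\p_\l u$ is a positive solution of the linearized equation. We show that near a two-plane solution of slope less than one, and near a degenerate point, $w$ grows by an arbitrarily large factor in one unit of rescaled time. In the degenerate case the solution itself is very small. There we use a parabolic version of the frequency formula of \cite{VW,KW} to show that the reaction is still strong enough to produce this growth.

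The estimate is used in two ways. Iterated over the scales that precede a single point, it makes the solution depend on $\l$ worse than any H\"older function. Monotonicity in $\l$ allows this only on a set of dimension zero, which gives Theorem \ref{main2}. Applied at the scales that follow a typical degenerate point, it shows that an arbitrarily small increase of $\l$ changes the solution by a definite amount. This is impossible for the maximal limit, and it is the main step toward Theorem \ref{main1}.

Several tools are adapted from elsewhere. The change of unknown in Section \ref{model} follows the treatment of the Allen--Cahn equation in \cite{I}. Inequality \eqref{qineq} is a parabolic relative of the Sternberg--Zumbrun inequality \cite{SZ}, and stability was used to prove nondegeneracy in the stationary problem in \cite{KaW}. Monotone families were used to obtain generic results in \cite{ES,FRS}. Theorem \ref{main1} may be compared with the multiplicity one theorem for mean curvature flow of surfaces \cite{BK}.

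Section \ref{prelim} constructs the maximal limit and recalls the monotonicity formula. Section \ref{freq} treats the frequency, and Section \ref{core} proves the instability estimate. Section \ref{points} analyzes regular points, points of lower density and two-plane points. Theorems \ref{main1} and \ref{main2} are proved in Sections \ref{ident} and \ref{generic}.

\section{Notation}

Points of space-time are written $X=(x_0,t_0)$ and $Y=(y,\tau)$. The operators $\n$, $\dvg$ and $\Delta$ act in space, and $\nu$ is a unit vector. We set
\[
Q_r(X)=B_r(x_0)\times(t_0-r^2,t_0+r^2),\qquad u_{X,r}(x,t)=r^{-1}u(x_0+rx,t_0+r^2t),
\]
and $\chi_{X,r}(x,t)=\chi(x_0+rx,t_0+r^2t)$. The $Q_r(X)$ are the balls of the parabolic distance, and $\dim$ is the corresponding Hausdorff dimension. A function is \emph{homogeneous of degree $d$} if $u(rx,r^2t)=r^du(x,t)$ for $t<0$ and $r>0$. It is \emph{self-similar} if this holds with $d=1$. We write $d\gamma=(4\pi)^{-n/2}e^{-|y|^2/4}dy$, and $L\ge1$ is a Lipschitz constant of $\phi$.

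\section{Preliminaries}\label{prelim}

\subsection{A model reaction term}\label{model}

Since $u^\l$ will not depend on $\beta$, we may compute with a convenient choice. Let $\beta_*(s)=e^{-s}-e^{-2s}$ and $\Psi(s)=\log(1+e^s)$. Let $u=u^{\e,\l}>0$ be the bounded solution of \eqref{eps} with $\beta_*$ in place of $\beta$ and with datum $\e\Psi((\phi+\l)/\e)$. It is increasing in $\l$. Define $v$ by $u=\e\Psi(v/\e)$, so that $v(\cdot,0)=\phi+\l$, and put
\begin{gather*}
g=\Psi'(v/\e)=1-e^{-u/\e},\qquad b=(1-g)/\e,\qquad f=gb=\Delta u-u_t,\\
P=|\n v|^2,\qquad E=|\n u|^2+g^2=g^2(1+P),\qquad z=\p_\l v,\qquad w=\p_\l u=gz.
\end{gather*}
Then $v_t-\Delta v=-b(1-P)$. With $\cL=\p_t-\Delta-2b\n v\cdot\n$, differentiation gives
\begin{gather}
\cL v=-b(1+P),\qquad \cL z=\frac f\e(1-P)z,\qquad \cL P=\frac{2f}\e P(1-P)-2|D^2v|^2,\label{lin}\\
E_t=2\dvg(u_t\n u)-2u_t^2,\label{energy}\\
\n E=2\dvg(\n u\otimes\n u)-2u_t\n u.\label{stress}
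\end{gather}

\begin{lemma}\label{grad}
We have $|\n v|\le L$, $z\ge1/L$ and $P\le1+2L^2(|v|+6\e)/\sqrt t$.
\end{lemma}

\begin{proof}
By approximation we may take $\phi$ smooth. Comparison with translates gives $|\n v|\le Lz$. Comparing $u$ and $w$ with the heat flows of their data shows that, for fixed $\e$, $z$ is bounded on bounded time intervals. So the maximum principle applies to \eqref{lin}, and it gives $P\le L^2$. Where $z<1/L$ we have $P<1$ and hence $\cL z\ge0$. Thus $z\ge1/L$.

Let $\s=2u-v+4\e$, so that $|v|+4\e\le\s\le|v|+6\e$, and let $\mathcal M=\cL+2fP/\e$. Then $\mathcal M(P-1)\le0$. Where $P\ge1$,
\[
\mathcal M\s=-(2g-1)b(1+P)-2fP+2fP\s/\e\ge4f.
\]
Put $\xi=\s/\sqrt t$, and let $h=2\xi-\xi^2$ for $\xi<1$ and $h=1$ otherwise. Where $P\ge1$ and $\xi<1$,
\[
\mathcal Mh\ge2(1-\xi)\Big(\frac{4f}{\sqrt t}-\frac\xi{2t}\Big)+\frac{2(2g-1)^2}t\ge0.
\]
Indeed, either $|2g-1|\ge\frac12$ and the last term dominates, or $4f\ge3/(4\e)\ge3/\sqrt t$. The set $\{P-1>L^2h\}$ lies in $\{P>1,\ \xi<1,\ t>16\e^2\}$, so it is empty by the maximum principle.
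\end{proof}

We call $u^{\e,\l}$ and all its rescalings \emph{model solutions}. A rescaling by $r$ has parameter $\e/r$ and some initial time $T$. It satisfies \eqref{lin}--\eqref{stress} and the two gradient bounds of Lemma \ref{grad}, with $t-T$ in place of $t$. By \eqref{energy}, for $\eta=\eta(x)$,
\begin{equation}\label{local}
\frac d{dt}\int E\eta^2+\int u_t^2\eta^2\le4\int|\n u|^2|\n\eta|^2 .
\end{equation}
Hence $\iint_{Q_r}u_t^2\le Cr^n$. Together with $|\n u|\le L$, this makes model solutions uniformly Lipschitz for the parabolic distance. The equation then gives $\iint_{Q_r}f\le Cr^{n+1}$.

\subsection{The maximal limit}

From now on, limits of $u^{\e_j,\l_j}$ with $\e_j\to0$ and $\l_j\to\l$ also count as limits at level $\l$. We use three standard facts from \cite{CV,CLW,W}: the approximating solutions are equicontinuous, each limit is caloric where it is positive, and
\begin{equation}\label{limsup}
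\limsup_{\{u>0\}\ni Y\to X}|\n u(Y)|\le1\qquad\text{for }X\in\Gamma .
\end{equation}
For the model these follow from Section \ref{model}. The next lemma is in the spirit of \cite{K}.

\begin{lemma}\label{comp}
If $u$ and $\tilde u$ are limits at levels $\l<\tilde\l$, possibly for different reaction terms, then $u\le\tilde u$.
\end{lemma}

\begin{proof}
Let $u=\lim u_j$, with parameters $\e_j$ and reaction term $\beta$ (possibly $\beta_*$). Choose $\kappa\in(\frac12,1)$ such that $\kappa\tilde u>u$ at time $0$ on the closure of a bounded open neighborhood $O$ of $\{\phi+\l\ge0\}$. Fix $A\in(\kappa^2,1)$. For small $m>0$ there is a Lipschitz, compactly supported $\tilde\beta$ with $0\le\tilde\beta\le A\beta$, $\tilde\beta(m)>0$ and $2\int_m^\infty\tilde\beta=\kappa^2$. Solve
\[
\Phi''=\tilde\beta(\Phi),\qquad \Phi(0)=m,\qquad \Phi'(0)=0,
\]
and put $\Phi_j(s)=\e_j\Phi(s/\e_j)$. For $s\ge0$ we have $m\e_j\le\Phi_j(s)=\kappa s+O(\e_j)$, and $\Phi_j''(s)=0$ for $s\ge C\e_j$.

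Suppose $h\ge0$ is continuous, is smooth and supercaloric where positive, and satisfies $A|\n h|^2\le1$ on $\{0<h<c\}$. Then $\Phi_j(h)$ is a weak supersolution of the equation for $u_j$ when $j$ is large. To see this, apply the chain rule to $\Phi_j((h-s)_+)$, using $\Phi_j'(0)=0$, and let $s\downarrow0$.

First take $h=d_++Kd_+^2$, where $K=C_0\rho^{-2}$ and
\[
d=(|x-x_0|^2+\rho^2/16)^{1/2}-\rho/2+(4n/\rho+2K)t .
\]
At time $0$ we have $h\ge C_0/4$ outside $B_\rho(x_0)$. Fix $C_0$ large in terms of the supremum of the data. If $\phi+\l\le-c<0$ on $B_\rho(x_0)$, comparison gives, for large $j$ and uniformly in such $x_0$,
\begin{equation}\label{quench}
u_j(x_0,t)\le m\e_j\qquad\text{for }t\le\rho/(16n/\rho+8C_0/\rho^2).
\end{equation}
Taking $\rho$ large shows that every limit has bounded support on bounded time intervals.

Taking $\rho$ small shows that, for all small $t_1>0$ and large $j$, we have $u_j\le\Phi_j(\tilde u)$ at time $t_1$ outside $O$. The same holds in $O$ by uniform convergence. By \eqref{limsup} and compactness, $h=\tilde u$ is admissible on each interval $[t_1,t_2]$. Hence $u\le\kappa\tilde u$ there.
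\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}(i)]
By Lemma \ref{comp}, limits at levels $\l_j\downarrow\l$ decrease to a function $u^\l$ that is independent of all choices. By a diagonal argument it is a limit at level $\l$ for each reaction term, and it is the largest one. The function
\[
\mathfrak m(\l)=\iint u^\l e^{-t}\,dx\,dt
\]
is finite and nondecreasing. Every limit at level $\l$ lies between $u^{\l-h}$ and $u^\l$ for all $h>0$. So the limit is unique at each continuity point of $\mathfrak m$.
\end{proof}

The construction and comparison with translates also give
\begin{equation}\label{order}
u^{\l+h}\downarrow u^\l\ \text{ as }h\downarrow0,\qquad u^{\l+h}(x,t)\ge u^\l(x+y,t)\ \text{ for }|y|\le h/L .
\end{equation}

\subsection{Limit pairs}

This subsection and the next adapt material from \cite{W} to the model.

\begin{lemma}\label{compact}
Let $u_j$ be model solutions with $\e_j\to0$ and initial times $T_j\to T\in[-\infty,\infty)$, bounded at some point. Along a subsequence, locally in $\{t>T\}$,
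\[
u_j\to u\text{ uniformly},\quad \n u_j\to\n u\text{ and }\p_tu_j\rightharpoonup u_t\text{ in }L^2,\quad g_j^2\to\chi\text{ and }f_ju_j\to0\text{ in }L^1 .
\]
Here $\chi\in\{0,1\}$. In $\{u>0\}$ the function $u$ is caloric and $\chi=1$. The measure $\mu=\Delta u-u_t\ge0$ satisfies $\mu(Q_r)\le Cr^{n+1}$ and $|\n\chi|\le2L\mu$. Finally, \eqref{stress} and \eqref{local} hold with $E=|\n u|^2+\chi$.
\end{lemma}

\begin{proof}
We may assume uniform convergence. The $f_j$ are bounded in $L^1_{\rm loc}$ and tend to zero uniformly on $\{u_j\ge c\}$ for each $c>0$. Hence $f_ju_j\to0$. Testing the equation for $u_j-u_k$ with $(u_j-u_k)\eta^2$ shows that the gradients converge strongly.

Since $|\n g_j^2|\le2Lf_j$, spatial mollifications approximate $E_j$ in $L^1_{\rm loc}$ uniformly in $j$. These mollifications are compact by \eqref{energy}. So a subsequence of $E_j$, and hence of $g_j^2$, converges strongly. Since $g_j(1-g_j)=\e_jf_j\to0$, we have $\chi\in\{0,1\}$. The other statements follow by passing to the limit.
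\end{proof}

We call $(u,\chi)$ a \emph{limit pair}, and \emph{entire} if $T=-\infty$. Entire pairs satisfy $|\n u|\le1$ by Lemma \ref{grad}. By diagonal arguments, the class of limit pairs is invariant under rescaling and has the same compactness property. Each $u^\l$ belongs to a limit pair, whose $\chi$ has bounded support on bounded time intervals by \eqref{quench}.

We record two consequences of \eqref{stress}. In the interior of $\{u=0\}$, $\chi$ is locally independent of $x$. If $u=\alpha(x\cdot\nu)_++\alpha'(x\cdot\nu)_-$ on a time interval, with $\alpha>0$, then either $\alpha'=\alpha$, or $(\alpha,\alpha')=(1,0)$ and $\chi=\chi_{\{u>0\}}$ there.

\subsection{The monotonicity formula}

Let $X$ be a zero of $u$. For $r=e^{-s}$ put $U(y,s)=u_{X,r}(y,-1)$ and
\[
H=\frac12\int U^2d\gamma,\qquad D=\int|\n U|^2d\gamma,\qquad Z=\int(1-\chi_{X,r}(y,-1))\,d\gamma,\qquad W=D-H-Z .
\]
For a model solution, with $g^2$ in place of $\chi$, we have $U_s=2\Delta U-y\cdot\n U+U-2rf$. Integration by parts gives
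\[
\int UU_s\,d\gamma=-2(D-H)-2\int rfU\,d\gamma,\qquad W_s=-\int U_s^2\,d\gamma-2\int rfU\,d\gamma .
\]
So for a limit pair, in the sense of distributions,
\begin{equation}\label{mono}
H_s=\int UU_s\,d\gamma=-2(W+Z),\qquad W_s\le-\int U_s^2\,d\gamma .
\end{equation}
The function $W$ is bounded, and we use its right-continuous representative. The \emph{density} at $X$ is $\Theta(X)=1+W(+\infty)$. For an entire pair we also set $\Theta(\infty)=1+W(-\infty)$.

If $W$ is constant, then by \eqref{mono} $u$ is self-similar about $X$ and
\begin{equation}\label{density}
\Theta(X)=\int\chi_{X,r}(y,-1)\,d\gamma\qquad\text{for almost every }r .
\end{equation}
This applies to limits of $(u_{X,r},\chi_{X,r})$ as $r\to0$, called \emph{tangent flows}, and to limits as $r\to\infty$, called \emph{blow-downs}. In particular $0\le\Theta\le1$. Blow-downs, and hence $\Theta(\infty)$, do not depend on $X$.

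The averages $\int_s^{s+1}W$ are continuous under convergence of pairs and of their zeros. By monotonicity, $\Theta$ is therefore upper semicontinuous under such convergence. For the same reason, any limit of $u_{X_j,r_j}$ with zeros $X_j\to X$ and $r_j\to0$ has $\Theta(\infty)\le\Theta(X)$.

\begin{lemma}\label{rigid}
Let $(u,\chi)$ be entire.
\begin{enumerate}
\item[(i)] If $Y=(y,\tau)$ is a zero with $\Theta(Y)\ge\Theta(\infty)$, then $u(Y+\cdot)$ coincides with every blow-down for $t\le0$. If $u$ is also self-similar about $0$, then $y\cdot\n u=\tau u_t=0$ for $t<0$.
\item[(ii)] If $u(Y)=0$ and $\chi=1$ for $t<\tau$, then $u=\theta|(x-y)\cdot\nu|$ for $t\le\tau$, for some $\nu$ and $\theta\in[0,1]$.
\item[(iii)] If $\chi\equiv1$, there are an affine function $\ell(x)$ and $T\in(-\infty,\infty]$ such that $u=|\ell|$ for $t\le T$ and $u=e^{(t-T)\Delta}|\ell|$ for $t>T$.
\end{enumerate}
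\end{lemma}

\begin{proof}
(i) The function $W$ at $Y$ is constant, which gives the first claim. In the second case, dilation gives $u(x+ry,t+r^2\tau)=u(x,t)$ for $t<0$ and $r>0$. Letting $r\to0$ yields first $y\cdot\n u=0$ and then $\tau u_t=0$.

(ii) Let $Y=0$. All zeros with $t\le0$ have density $1=\Theta(\infty)$, so $u$ is self-similar. By the strong maximum principle it has a zero at a negative time. By (i), for $t\le0$ the function $u$ is independent of $t$, and its zero set is a linear subspace along which it is invariant. Codimension two or more is impossible: the subspace would be removable, and $u$ would be a nonconstant harmonic function with a minimum. So $u=0$, or the subspace is a hyperplane. In the latter case the two slopes agree by \eqref{stress}.

(iii) If $u$ has no zero, it is an entire nonnegative Lipschitz caloric function, hence constant. Otherwise let $T$ be the supremum of the times of the zeros, and use (ii).
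\end{proof}

\section{The frequency formula}\label{freq}

In this section $u=u^\l$. The \emph{set of highest density} is
\[
\Sigma^H=\{X:\ t_0>0,\ u(X)=0,\ \Theta(X)=1\}.
\]
At $X\in\Sigma^H$ we have $W\ge0$. Also $H>0$. Otherwise $u$ would vanish from some earlier time on, and $\chi$ would then be independent of $x$ and hence zero. Put
\[
N_X=N=W/H\ge0,\qquad V=Z/H\ge0,\qquad \d_X(r)=H(-\log r)^{1/2}.
\]
Completing the square in \eqref{mono} gives the following Gaussian version (compare \cite{Po}) of the frequency formula of \cite{VW,KW}:
\begin{equation}\label{frequency}
(\log H)_s=-2(N+V),\qquad N_s\le-\frac1H\int\big(U_s+(N+V)U\big)^2d\gamma-2V(N+V).
\end{equation}
So $N$ decreases to a limit $N_X(\infty)$, and $V^2$ is integrable at $+\infty$. Consequently, for small $r$ and with constants depending on $X$,
\begin{equation}\label{doubling}
\d_X(2r)\le C\d_X(r),\qquad \d_X(r)\ge r^C,\qquad \sup_{Q_r(X)}u\le Cr\d_X(r),\qquad \mu(Q_r(X))\le Cr^{n+1}\d_X(r).
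\end{equation}
For the third bound, compare $u$ with the heat flow of $u(\cdot,t_0-4r^2)$ and use the Cauchy--Schwarz inequality. The fourth follows by testing with a cutoff function.

As $r\downarrow0$, $\d_X(r)$ decreases to a limit $\theta(X)$. By Lemma \ref{rigid}(ii), $\theta(X)\le1$ and every tangent flow at $X$ equals $\theta(X)|x\cdot\nu|$ for $t\le0$, for some $\nu$. We split $\Sigma^H$ into $\Sigma_{**}=\{\theta>0\}$ and $\Sigma_z=\{\theta=0\}$.

\begin{lemma}\label{blow}
Let $X_j\to X$ in $\Sigma^H$ and $r_j\to0$. Suppose that $N_{X_j}(s-\log r_j)\to N_0$ for every $s$, as is the case when $X_j\equiv X$. Put $\d_j=\d_{X_j}(r_j)$. Along a subsequence, locally in $\{t<0\}$,
\[
u_{X_j,r_j}/\d_j\to\hat u\ \text{ in $L^2$ and weakly in }W^{1,2},\qquad (1-\chi_{X_j,r_j})/\d_j^2\to0\ \text{ in }L^1 .
\]
The limit is homogeneous of degree $1+N_0$, and $\int\hat u(\cdot,-1)^2d\gamma=2$. The measure $\hat\mu=\Delta\hat u-\hat u_t\ge0$ is nonzero on every slab $\R^n\times(t_1,t_2)$ with $t_1<t_2\le0$.
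\end{lemma}

\begin{proof}
Consider bounded intervals of the shifted variable $s$. By \eqref{frequency}, $V\to0$ in $L^2$, and $H/\d_j^2$ stays between positive constants. Moreover $(U_s+N_0U)/\d_j\to0$ in $L^2(d\gamma\,ds)$, and $D/H=1+N+V$. The convergence, homogeneity and normalization now follow from the compactness of $W^{1,2}(\gamma)\subset L^2(\gamma)$. If $\hat\mu$ vanished on a slab, then by homogeneity $\hat u$ would be caloric and positive for $t<0$. Since $\hat u(0,t)\to0$ as $t\uparrow0$, this contradicts Harnack's inequality.
\end{proof}

\begin{corollary}\label{chi}
We have $\chi=\chi_{\{u>0\}}$ almost everywhere. In particular $\Sigma^H\subset\Gamma$.
\end{corollary}

\begin{proof}
A parabolic Lebesgue density point of $\{u=0,\ \chi=1\}$ would belong to $\Sigma^H$, and Lemma \ref{blow} would give $\hat u=0$ there.
\end{proof}

\section{Core estimates}\label{core}

Let $B$ be a ball centered at the origin, $B^\pm=B\cap\{\pm x_n>0\}$, and $I$ a bounded open interval. Throughout this section, $u_j$ are model solutions whose initial times tend to $-\infty$, and $0<\d_j\to\theta\in[0,1)$. We assume that on compact subsets of $B\times I$
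\begin{equation}\label{hyp}
u_j/\d_j\text{ is bounded and converges in $L^1$ to some }\hat u,\qquad \e_j+\iint(1-g_j^2)=o(\d_j^2).
\end{equation}
If $\theta>0$ we also assume $\hat u=|x_n|$. We often drop the index $j$. All estimates are local in $B\times I$.

\subsection{The set of large gradient}

\begin{lemma}\label{large}
Let $a=(1+\theta^2)/2$. On compact subsets of $B\times I$,
\[
\iint(P+u_t^2)\le C\d^2,\qquad \iint u_t^2\to0,\qquad |\{P>a\}|=o(\d^2).
\]
The first bound does not use the convergence of $u_j/\d_j$.
\end{lemma}

\begin{proof}
Caccioppoli's inequality for the subcaloric function $u$ gives $\iint|\n u|^2\le C\d^2$. Both $|E-1|$ and $P$ are at most $|\n u|^2+L^2(1-g^2)$. So \eqref{energy} gives the first bound.

If $\theta>0$, Lemma \ref{compact} shows that $P\to\theta^2$ and $E\to1+\theta^2$ in measure, that $\n u$ converges strongly, and that $u_t\rightharpoonup0$. This proves the third claim, and \eqref{energy} gives the second.

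Let $\theta=0$. It suffices to show that $F=\{|\n u|^2>\frac14\}$, intersected with a compact set, has measure $o(\d^2)$. We use a stopping time argument as in \cite{CP}. Fix a small $s_0$. For $Y\in F$, take the largest $s\le s_0$ such that the mean of $|\n u|^2$ over $Q_s(Y)$ is at least $\frac1{16}$. These radii tend to zero uniformly. Select disjoint cylinders $Q^i$ of this kind whose concentric dilates $5Q^i$ cover $F$. Then $\sum|Q^i|\le C\d^2$.

We claim that for each $\kappa>0$ there is $R$ such that, for large $j$, every $Q^i$ satisfies
\begin{equation}\label{alt}
|F\cap5Q^i|\le\kappa|Q^i|\qquad\text{or}\qquad\iint_{RQ^i}(1-g^2)\ge|Q^i|/R .
\end{equation}
If not, rescale counterexamples with $R,j\to\infty$ to $Q_1$. The rescaled solutions have $g\to1$ in $L^1_{\rm loc}(\R^{n+1})$. For each $\rho\ge1$, the mean of $|\n u|^2$ over $Q_\rho$ is eventually at most $\frac1{16}$.

If $u(0)\to\infty$, then $f\le1/u\to0$ locally uniformly. By Liouville's theorem the gradients subconverge to a constant vector, of squared length at most $\frac1{16}$. If $u(0)$ stays bounded, then $g\to1$ forces $\e\to0$, and we obtain an entire pair with $\chi\equiv1$. In Lemma \ref{rigid}(iii), the bound on the means gives $|\n\ell|^2\le\frac18$. So the limit has $|\n u|^2\le\frac18$ everywhere. In both cases the first alternative in \eqref{alt} eventually holds, which proves the claim.

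On cylinders satisfying the second alternative, the maximal function of $1-g^2$, restricted to a fixed compact set, is at least $c(R)>0$. The weak $L^1$ inequality gives $|F|\le C\kappa\d^2+C(R)\,o(\d^2)$. Since $\kappa$ is arbitrary, the lemma follows.
\end{proof}

\subsection{The instability estimate}

\begin{proposition}\label{instab}
Suppose that $\hat u$ is not caloric in $B\times(t_1,t_2)$, where $t_1<t_2$ lie in $I$. Let $a_j>0$ be numbers such that
\[
\liminf_{j\to\infty}\big|\{w_j\ge a_j\}\cap(B^+\times I)\cap\{t<t_1\}\big|>0 .
\]
Then $w_j/a_j\to\infty$ in measure on $(B^+\times I)\cap\{t>t_2\}$.
\end{proposition}

\begin{proof}
It is enough to argue along subsequences.

\emph{Step 1: a differential inequality.} Let $\omega=\sqrt{1+P}$ and
\[
q=\log\frac{w}{a_j\sqrt E}=\log\frac z{a_j\omega}.
\]
Since $\n\log E=2b\n v+2\n\log\omega$, the equations \eqref{lin} give
\[
q_t-E^{-1}\dvg(E\n q)=|\n q|^2+\omega^{-2}\Big(|D^2v|^2+\frac f\e(1-P)\Big)-|\n\log\omega|^2 .
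\]
As $|\n\log\omega|^2\le P\omega^{-4}|D^2v|^2$, we obtain
\begin{equation}\label{qineq}
Eq_t-\dvg(E\n q)\ge E|\n q|^2+\cA-\cR,
\end{equation}
where
\[
\cA=\frac{g^2|D^2v|^2}{1+P}+\frac{g^2f}\e(1-P)_+,\qquad \cR=\frac{g^2f}\e(P-1)_+ .
\]
The term $\cR$ is bounded in $L^1_{\rm loc}$. Indeed, $m(s)=\int_{-\infty}^s\Psi''(\xi)(6+|\xi|)\,d\xi$ is bounded, and Lemma \ref{grad} gives $\cR\le C\,\n u\cdot\n[m(v/\e)]$. Since $\Delta u\ge u_t$, every test function $\eta\ge0$ satisfies
\[
\iint\cR\eta\le-C\iint m(v/\e)(\n u\cdot\n\eta+u_t\eta)\le C .
\]

\emph{Step 2: a slow truncation.} By Lemma \ref{large}, we can choose $M=M_j\to\infty$ so slowly that on each compact set
\begin{equation}\label{slow}
M\Big(\e+\iint(1-g^2)+|\{P>a\}|\Big)=o(\d^2).
\end{equation}
Put $K=k(q/M)$ with $k(s)=(1+e^{-s})^{-1}$, and $\psi=k'(q/M)=K(1-K)$. We have $|k''|\le k'\le\frac14$. So for $M\ge2$, \eqref{qineq} yields
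\[
EK_t-\dvg(E\n K)\ge\frac\psi M(\cA-\cR)+2ME|\n K|^2 .
\]
Combining this with \eqref{energy} and $2|u_t\n u\cdot\n K|\le u_t^2+E|\n K|^2$, we get
\begin{equation}\label{Kineq}
(EK)_t-\dvg(E\n K+2Ku_t\n u)\ge\frac{\psi\cA}M+ME|\n K|^2-3u_t^2-\frac\cR M .
\end{equation}
Test with the square of a cutoff function and absorb the term linear in $\n K$. This gives
\begin{equation}\label{bounds}
\iint\psi\cA\le CM,\qquad \iint E|\n K|^2\le C/M .
\end{equation}

\emph{Step 3: the limit of $K$.} Let $G=B$ if $\theta=0$, and let $G$ be either of $B^\pm$ if $\theta>0$. Since $u\to\theta|x_n|$, which is caloric in $G\times I$, we have $f\to0$ in $L^1_{\rm loc}(G\times I)$. Hence
\[
|\n(g^2K)|\le g|\n K|+2Lf\to0\qquad\text{in }L^1_{\rm loc}(G\times I).
\]
Also $g\to1$ and $E\to1+\theta^2$ in measure. For $0\le\eta\in C_c^\infty(G)$, \eqref{Kineq}, \eqref{bounds} and Lemma \ref{large} show that the negative part of $\frac d{dt}\int EK\eta$ tends to zero in $L^1_{\rm loc}(I)$. By Helly's theorem and Poincar\'e's inequality, a subsequence satisfies
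\[
K\to y_G(t)\quad\text{in measure on }G\times I,
\]
where $y_G:I\to[0,1]$ is nondecreasing. Thus $\psi\to\psi_\infty=y_G(1-y_G)$ on $G\times I$.

\emph{Step 4: the weighted reaction is small.} Fix $0\le\eta\in C_c^\infty(B\times I)$. We claim that
\begin{equation}\label{small}
\iint f\psi\eta=o(\d).
\end{equation}
Let $\zeta=\zeta(P)\in[0,1]$ be smooth, equal to $0$ for $P\le a$ and to $1$ for $P\ge(1+a)/2$. Since $f=\Delta u-u_t$, integration by parts and \eqref{bounds} give
\[
\iint f\psi\zeta\eta\le C\iint_{\{P>a\}}\big(\psi g|D^2v|+g|\n K|+|u_t|+1\big)\le C\big(M|\{P>a\}|\big)^{1/2}.
\]
Here and below, all sets are intersected with $\supp\eta$.

Where $\zeta<1$ we have $1-P\ge c>0$. If in addition $g\ge\frac12$, then $f\le C\e\cA$. If $g<\frac12$, we use $f\le Cf(1-P)=C(g\Delta v-u_t)$. Therefore
\[
\iint f\psi(1-\zeta)\eta\le C\e M+C\big(M|\{g<\tfrac12\}|\big)^{1/2}.
\]
Now \eqref{small} follows from \eqref{slow}.

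\emph{Step 5: conclusion.} On the other hand,
\[
\iint f\psi\eta=-\iint\psi(\n u\cdot\n\eta+u_t\eta)-\iint\eta\,\n u\cdot\n\psi .
\]
Since $|\n u\cdot\n\psi|\le\sqrt P\,g|\n K|$, the last integral is $O(\d M^{-1/2})$. The derivatives of $u/\d$ converge weakly in $L^2_{\rm loc}$. Dividing by $\d$ and using \eqref{small}, we find
\[
\iint\psi_\infty(\n\hat u\cdot\n\eta+\hat u_t\eta)=0 .
\]
If $\theta>0$, then $\hat u=|x_n|$. The identity says that the two nonnegative one-sided values of $\psi_\infty$ add up to zero, so both vanish. If $\theta=0$, it says that $\Delta\hat u=\hat u_t$ in $B$ at almost every time where $\psi_\infty\ne0$. In either case, let $y=y_G$ for the set $G$ containing $B^+$. Then $y\in\{0,1\}$ on a subset of $(t_1,t_2)$ of positive measure.

On $\{w\ge a_j\}$ we have $q\ge-C$, so $K\ge\frac13$ for large $j$. By hypothesis, then, $y>0$ at some time before $t_1$. Since $y$ is nondecreasing, $y=1$ after $t_2$. Thus $q\to\infty$ in measure there, and so does $w/a_j=e^q\sqrt E$.
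\end{proof}

\section{Analysis of regular and singular points}\label{points}

\subsection{Regular points}

\begin{lemma}\label{clear}
The following hold for limit pairs.
\begin{enumerate}
\item[(i)] If $u(x_1,t_1)>0=u(x_2,t_1)$, there are zeros $Y$ with $\Theta(Y)\ge\frac12$, $|y-x_1|\le|x_2-x_1|$ and $\tau$ arbitrarily close to $t_1$.
\item[(ii)] If $(u_j,\chi_j)$ converges to a pair that vanishes on an open set $O$, then $u_j=\chi_j=0$ on each compact subset of $O$ for large $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Fix a small $s>0$. Increase $\rho$ from zero until the ellipsoid
\[
\{|x-x_1|^2/\rho^2+(t-t_1)^2/s^2\le1\}
\]
first meets a zero $Y$. This point is not on the axis $\{x=x_1\}$. So each tangent flow at $Y$ has $\chi=1$ on a half-space, and \eqref{density} applies.

(ii) Work in a small closed cylinder $B\times I$ well inside $O$. By \eqref{local}, $\int_BE_j\to0$ uniformly for almost all times near $I$. So for large $j$, each slice $u_j(\cdot,t)$, $t\in I$, has a zero in $B$. If some slice also had a positive value in $B$ for infinitely many $j$, then (i) would give zeros of density at least $\frac12$ accumulating in $O$. This contradicts upper semicontinuity. Hence $u_j=0$ in the cylinder. Then $\chi_j$ is independent of $x$ there, and so it vanishes.
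\end{proof}

From now on $u=u^\l$. We note that $\Theta>0$ on $\Gamma$. Indeed, a tangent flow of density zero vanishes for $t<0$. It then vanishes for all $t$, by \eqref{local} with $\eta=e^{-|x|}$ and Gronwall's inequality, and Lemma \ref{clear}(ii) applies.

We use the following form of \cite[Theorem 8.4]{AW}. \emph{There is $\s_0>0$ with this property. Let $(u,\chi)$ be a rescaled limit of \eqref{eps} in the sense of \cite{W}, with $0\in\p\{u>0\}$. Suppose that in $Q_1$ we have $u=\chi=0$ for $x_n\le-\s$ and $|\n u|\le1+\s_0\s^2$, where $\s\le\s_0$. Then $\p\{u>0\}\cap Q_{1/4}$ is a H\"older graph, of class $C^{1,\alpha}$ in space, with H\"older continuous space normal.}

This applies to $u^\l$, which is a limit for a smooth $\beta$. The phase function of \cite{W} agrees with our $\chi$, since both satisfy \eqref{stress} and vanish for large $|x|$.

\begin{proposition}\label{regular}
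If a tangent flow at $X$ equals $(x_n)_+$ for $t<0$, then $X$ is regular. Near a regular point, $\mu=\cH^{n-1}\llcorner\p\{u(\cdot,t)>0\}\,dt$.
\end{proposition}

\begin{proof}
We first show that an entire pair with $U=(x_n)_+$ for $t<0$ satisfies this for all $t$. Suppose that $T<\infty$ is the last time up to which it does. Shortly after $T$, the slices of $U$ have positive values by continuity, and zeros by \eqref{local}. Lemma \ref{clear}(i) gives a zero later than $T$ with density at least $\frac12=\Theta(\infty)$. Lemma \ref{rigid}(i) then contradicts the choice of $T$.

Lemma \ref{clear}(ii) and \eqref{limsup} now give the hypotheses of \cite{AW}. So near $X$, the set $\{u>0\}$ is one side of a graph with continuous space normal, and $0<\Theta<1$ on this graph.

Let $Y$ be a point of the graph. Rotate so that its inner normal is $e_n$, and let $U$ be a tangent flow at $Y$. By Corollary \ref{chi} and \eqref{density}, its phase function for $t<0$ is the characteristic function of $\{x_n>c\sqrt{-t}\}$, for some $c\in\R$. In that region $U>0$, because a zero would have density $1$. So for $U_0=U(\cdot,-1)$, the nonnegative measure
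\[
\Delta U_0-\tfrac12y\cdot\n U_0+\tfrac12U_0
\]
is supported on $\{y_n=c\}$. With Gaussian weight, its mass is positive and its integral against $y_n$ is zero. Hence $c=0$ and $\Theta(Y)=\frac12$.

Now let $U$ be a limit of $u_{Y_j,r_j}$, where $Y_j\to Y$ on the graph and $r_j\to0$. Then $\frac12\le\Theta(0)\le\Theta(\infty)\le\frac12$, so $U$ is self-similar and the preceding argument applies. Odd reflection and Liouville's theorem give $U=\alpha(x_n)_+$ for $t<0$. By \eqref{stress} $\alpha=1$, and so $U=(x_n)_+$ for all $t$. Given points $X_j\to Y$ in $\{u>0\}$, apply this with $Y_j$ a nearest point of $\Gamma$ and $r_j$ its parabolic distance to $X_j$. We get $\n u(X_j)\to e_n$. Thus $X$ is regular.

The formula for $\mu$ follows by letting $s\downarrow0$ in $(\Delta-\p_t)(u-s)_+=|\n u|\,\cH^{n-1}\llcorner\{u(\cdot,t)=s\}\,dt$.
\end{proof}

\subsection{Singular points of lower density}

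Let $\mathcal S$ consist of the sets $\Pi\times\{0\}$ and $\Pi'\times\R$, where $\Pi$ and $\Pi'$ are linear subspaces of $\R^n$ of dimension at most $n-1$ and $n-3$ respectively. We use the standard dimension reduction (compare \cite{Wh}).

\begin{lemma}\label{reduce}
Let $A\subset\Gamma$. Suppose that for every $X\in A$ and $r_j\to0$ there are a subsequence and $S\in\mathcal S$ with the following property: whenever $Y_j\in A$ and $\Theta(Y_j)\to\Theta(X)$, the points $Y_j$, rescaled by $r_j$ about $X$, accumulate only in $S$. Then $\dim A\le n-1$.
\end{lemma}

\begin{proof}
Fix $d>n-1$ and a small $\rho>0$. Arguing by contradiction, each $X\in A$ has an integer $m$ such that, for $r\le1/m$, the set
\[
\{Y\in A\cap Q_{2r}(X):|\Theta(Y)-\Theta(X)|\le1/m\}
\]
lies within distance $\rho r$ of $X+S$ for some $S\in\mathcal S$. Split $A$ into countably many pieces on which $m$ is constant and $\Theta$ oscillates by at most $1/m$. A subset of a piece with diameter at most $r\le1/m$ is covered by $C\rho^{1-n}$ sets of diameter at most $\rho r$. If $C\rho^{d+1-n}<1$, iteration shows that each piece has zero $d$-dimensional measure.
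\end{proof}

\begin{proposition}\label{lower}
The singular points outside $\Sigma^H$ form a set of dimension at most $n-1$.
\end{proposition}

\begin{proof}
Let $U$ be a tangent flow at such a point $X$, and let $\Pi$ be the space of directions along which $U$ is invariant for $t<0$. Since $0<\Theta(X)<1$, \eqref{density} shows that $U\not\equiv0$ for $t<0$. As $\sqrt{-t}$ is not caloric, $\Pi\neq\R^n$.

By upper semicontinuity, the accumulation points in Lemma \ref{reduce} are zeros of $U$ with density at least $\Theta(\infty)$. By Lemma \ref{rigid}(i) they lie in $\Pi\times\R$, and in $\Pi\times\{0\}$ unless $U$ is independent of $t$ for $t<0$. In that last case $\Pi$ has dimension at most $n-3$. Otherwise $U$ would be a one-homogeneous function of at most two variables, harmonic where positive, and hence a half-plane or a two-plane solution. This would make $X$ regular or put it in $\Sigma^H$.
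\end{proof}

\subsection{Two-plane points}

\begin{lemma}\label{merge}
Let $X\in\Sigma_{**}$ and $\theta=\theta(X)$. Suppose that every tangent flow $U$ at $X$ satisfies $U(\cdot,t)\ge U(\cdot,0)$ for $t>0$. Then $u(x_0,t_0+r^2)\ge\theta r$ for all small $r$, and every tangent flow is positive and caloric for $t>0$.
\end{lemma}

\begin{proof}
The slice $u(\cdot,t_0)$ has positive values arbitrarily near $x_0$. So $u^{\l+h}(X)>0$ for all $h>0$, by \eqref{order}. Suppose that the inequality fails for arbitrarily small $r$. By \eqref{order} and continuity, there are $h_j>0$ and $r_j\to0$ such that
\[
u^{\l+h_j}(x_0,t_0+r^2)\ge\theta r\quad\text{for }r\le r_j,\qquad\text{with equality at }r=r_j .
\]
Let $\tilde U$ be a limit of $(u^{\l+h_j})_{X,r_j}$. It dominates a tangent flow of $u$, so $\tilde U\ge\theta|x\cdot\nu|$ at all times. Its phase function is therefore identically $1$. In Lemma \ref{rigid}(iii) we must have $|\ell|=\theta'|x\cdot\nu|$ with $\theta'\ge\theta$. Since $\tilde U(0,t)\ge\theta\sqrt t$ for $0<t\le1$, we have $T\le0$. But then
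\[
\theta=\tilde U(0,1)=2\theta'\sqrt{(1-T)/\pi}\ge2\theta/\sqrt\pi,
\]
which is false. The last assertion follows from the inequality and Lemma \ref{rigid}(iii).
\end{proof}

\begin{proposition}\label{twoplane}
We have $\dim\Sigma_{**}\le n$. The conclusion of Lemma \ref{merge} holds at every point of $\{\theta=1\}$, and $\dim\{\theta=1\}\le n-1$.
\end{proposition}

\begin{proof}
Since $u_t^2$ is locally integrable, $r^{-n}\iint_{Q_r(X)}u_t^2\to0$ outside a set of dimension at most $n$. Where this limit holds, all tangent flows are independent of time. By Lemma \ref{merge}, such a point is not in $\Sigma_{**}$.

Let $U$ be a tangent flow with $U(\cdot,0)=|x_n|$. For small $\kappa>0$, the function
\[
h=\pm(1+\kappa)x_n-\kappa\big(|x|^2+(2n+1)t+1\big)
\]
is strictly subcaloric, lies strictly below $U$ at time $0$, and is negative for large $|x|$. On its zero set, $|\n h|^2=(1+\kappa)^2-4\kappa^2((2n+1)t+1)$. This exceeds $1$ on any given bounded time interval if $\kappa$ is small. Since $|\n U|\le1$ and $U$ is caloric where positive, $h$ has no first contact with $U$ in that interval. Letting $\kappa\to0$ gives $U\ge|x_n|$, so Lemma \ref{merge} applies.

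Thus $\{\theta=1\}$ is the union of its subsets $A_m$ on which $u(x_0,t_0+r^2)\ge r$ for all $r\le1/m$. In a tangent flow $U$ at a point of $A_m$, any accumulation point $Y$ of rescaled points of $A_m$ satisfies $U(Y)=0$ and $U(y,\tau+r^2)\ge r$ for all $r>0$. This forces $y\cdot\nu=0$ and $\tau=0$. Lemma \ref{reduce} finishes the proof.
\end{proof}

\section{Identification of the measure $\Delta u-u_t$}\label{ident}

To prove Theorem \ref{main1}(ii), it remains to show that $\mu(\Sigma_z)=0$. We first describe typical degenerate points, both backward and forward in time.

\subsection{Analysis of frequency blow-ups}

\begin{lemma}\label{typical}
For $\mu$-almost every $X\in\Sigma_z$ there are radii $r_k=2^{-k}r_0$ and unit vectors $\nu_k$ such that, with $\d_k=\d_X(r_k)$,
\begin{equation}\label{static}
\frac{\d_{k+1}}{\d_k}\to1,\qquad \frac{u_{X,r_k}}{\d_k}-|x\cdot\nu_k|\to0\ \text{ and }\ \frac{1-\chi_{X,r_k}}{\d_k^2}\to0\quad\text{in }L^1_{\rm loc}(\R^{n+1}).
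\end{equation}
\end{lemma}

\begin{proof}
By the theorems of Egorov and Lusin, it suffices to work in a compact set $A\subset\Sigma_z$ on which $N_X(s)\to N_X(\infty)$ uniformly and $N_X(\infty)$ is continuous. Then Lemma \ref{blow} applies to all convergent sequences in $A$. Put $Q_r^+(X)=Q_r(X)\cap\{t>t_0+r^2/2\}$. Almost every $X\in A$ has two properties:
\begin{enumerate}
\item[(a)] $\mu(Q_r(X)\setminus A)=o(r^{n+1}\d_X(r))$;
\item[(b)] $A$ meets $Q_r^+(X)$ for arbitrarily small $r$.
\end{enumerate}
For (a), the Vitali covering lemma gives $\mu(Q_r(X)\setminus A)=o(\mu(Q_{5r}(X)))$ almost everywhere in $A$, and we use \eqref{doubling}. The set where (b) fails is a countable union of sets on which $|t-t'|\le|x-x'|^2$. It has dimension at most $n$, so it is $\mu$-null.

Fix $X$ satisfying (a) and (b). By (a), if $u_{X,r_j}/\d_X(r_j)\to\hat u$ on an open set, then every point of $\supp\hat\mu$ there is a limit of rescaled points of $A$.

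\emph{Step 1: backward limits.} Let $\hat u$ be a limit at $X$ given by Lemma \ref{blow}, of degree $d$. Let $Y\in\supp\hat\mu$ with $\tau<0$. Apply Lemma \ref{blow} also at points of $A$ whose rescalings tend to $Y$. Both limits are nonzero on every slab in $\{t<\tau\}$, so the two normalizations are comparable. Hence $\hat u$ is also homogeneous of degree $d$ about $Y$.

Subtracting the two Euler identities gives $y\cdot\n\hat u+2\tau\hat u_t=0$ for $t<\tau$. By dilation, $y\cdot\n\hat u+2\rho\tau\hat u_t=0$ for $t<\rho^2\tau$ and every $\rho>0$. So $\hat u_t=0$ and $y\cdot\n\hat u=0$.

Thus $\hat u=\hat u(x)$ is nonnegative, subharmonic, not harmonic, and harmonic outside the subspace along which it is invariant. This subspace must be a hyperplane. Therefore $\hat u=\alpha(x\cdot\nu)_++\alpha'(x\cdot\nu)_-$ and $d=1$.

The identity $2|\n u|^2=(\Delta-\p_t)u^2$ holds both for the normalized rescalings and for $\hat u$. So the gradients converge strongly in $L^2_{\rm loc}$. Divide \eqref{stress} by $\d_X(r_j)^2$ and pass to the limit, using the bound on $1-\chi$ in Lemma \ref{blow}. This gives $\alpha=\alpha'$, and the normalization gives $\hat u=|x\cdot\nu|$. Since $N_X(\infty)=0$, \eqref{frequency} shows that $\d_X(r/2)/\d_X(r)\to1$.

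\emph{Step 2: forward limits.} Suppose that $r_j\to0$ and $Y_j\in A\cap Q^+_{r_j}(X)$. Pass to a subsequence so that the rescaled points tend to some $Y$, with $\tau\ge\frac12$. Apply Lemma \ref{blow} at $Y_j$. The normalizations are again comparable. So $u_{X,r_j}/\d_X(r_j)$ subconverges on $\{t<\tau\}$, and $(1-\chi_{X,r_j})/\d_X(r_j)^2\to0$ there. The limit is self-similar about $Y$ and equals $|x\cdot\nu|$ for $t<0$. Hence it equals $|x\cdot\nu|$ for all $t<\tau$.

In particular $(0,\frac3{16})\in\supp\hat\mu$, so $A$ meets $Q^+_{r_j/2}(X)$ for large $j$. This shows that, for all small $r$, if $A$ meets $Q_r^+(X)$ then it meets $Q^+_{r/2}(X)$. By (b), there is $r_0$ such that $A$ meets $Q_{r_k}^+(X)$ for every $r_k=2^{-k}r_0$. We obtain \eqref{static} on $\{t<\frac12\}$. Shifting $k$ by a fixed amount gives it on every compact set.
\end{proof}

\subsection{Exclusion of typical degenerate points}

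\begin{proposition}\label{nodeg}
No point $X\in\Sigma_z$ satisfies \eqref{static}.
\end{proposition}

\begin{proof}
Suppose that $X$ does. From $\d_{k+1}/\d_k\to1$, \eqref{doubling} and the Lipschitz bound, we get
\begin{equation}\label{growth}
\d_k\ge cr_k,\qquad u_{X,r_k}\le C\d_k(1+|x|^2+|t|).
\end{equation}
The slice $u(\cdot,t_0)$ does not vanish near $x_0$. Otherwise comparison with the heat flow would make $u$ exponentially small on $Q^+_{r_k}(X)$, contrary to \eqref{static}. By \eqref{order}, $u^{\l+h}(X)>0$ for all $h>0$.

Fix $c_0>0$ such that no function within distance $c_0$ of $|x_n|$ in $L^1(Q_1)$ is caloric in $B_1\times(\frac12,\frac34)$. We consider only those $h>0$ for which the limit at level $\l+h$ is unique, and set
\[
d_k(h)=\d_k^{-1}\iint_{Q_1}(u^{\l+h}-u)_{X,r_k}.
\]
We claim that there is $k_0$, independent of $h$, such that
\begin{equation}\label{step}
k\ge k_0\ \text{ and }\ d_k(h)\le c_0\quad\Longrightarrow\quad d_{k+1}(h)\le c_0 .
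\end{equation}
This gives a contradiction. Indeed, $d_{k_0}(h)\le c_0$ for small $h$ by \eqref{order}, while $u^{\l+h}(X)>0$ implies $d_k(h)\to\infty$.

\emph{Step 1: setup.} Suppose that \eqref{step} fails along a subsequence, with $h=h_k$. We may assume $\nu_k\to e_n$. Write $u=\lim u^{\e_i,\l_i}$, with $g^2\to\chi$ along this sequence. For $i=i(k)$ consider
\[
u_k^\s=(u^{\e_i,\s})_{X,r_k},\qquad w_k^\s=\p_\s u_k^\s,\qquad \s\in[\l_i,\l+h_k].
\]
Let $u_k^-$ and $u_k^+$ be the first and last members. Choose $i(k)$ so large that the following are at most $\d_k^3$: the parameter $\e_i/r_k$; the uniform distances on $\{|t|\le1\}$ from $u_k^-$ and $u_k^+$ to the rescalings of $u$ and $u^{\l+h_k}$; and the $L^1(Q_1)$ distance from $g^2$ for $u_k^-$ to $\chi_{X,r_k}$.

The functions $u_k^+/\d_k$ are subcaloric and bounded in $L^1(Q_1)$, so they are locally bounded in $Q_1$. Also $g$ increases with $\s$. By the first bound in Lemma \ref{large}, any sequence $u_k^{\s_k}$ therefore has a subsequence satisfying \eqref{hyp} in $Q_1$, with $\theta=0$. By the choice of $c_0$, its limit $\hat u$ is not caloric in $B_1\times(\frac12,\frac34)$.

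Since $d_{k+1}(h_k)>c_0$, we have $\iint_{Q_{1/2}}(u_k^+-u_k^-)\ge c\d_k$. We use Fubini's theorem and the local bound, pass to a subsequence, and reflect in $x_n$ if necessary. This gives a compact set $F\subset B_1^+$, a constant $c_1>0$ and times $s_k\in(-\frac14,\frac14)$ such that
\[
\int_F(u_k^+-u_k^-)(\cdot,s_k)\ge2c_1\d_k,\qquad u_k^-(\cdot,s_k)/\d_k\to|x_n|\ \text{ in }L^1_{\rm loc}(\R^n).
\]

\emph{Step 2: a lower bound in measure for $w_k^\s$.} Regard $f$ as a function of $u$. Let $p_k(x,t;y)$ be the fundamental solution of $\p_t-\Delta+f(u_k^-)/u_k^-$ with pole at $(y,s_k)$. It lies between $0$ and the heat kernel. Since $\beta_*(s)/s$ is decreasing,
\[
f'(u_k^\s)\le f(u_k^\s)/u_k^\s\le f(u_k^-)/u_k^- .
\]
Hence, for $t>s_k$,
\begin{equation}\label{kernel}
u_k^-(x,t)=\int p_k(x,t;y)u_k^-(y,s_k)\,dy,\qquad w_k^\s(x,t)\ge\int p_k(x,t;y)w_k^\s(y,s_k)\,dy .
\end{equation}
Take $\eta\in C_c^\infty(B_1^+)$ with $0\le\eta\le1$ and $\eta=1$ near $F$. For $0<\tau<\frac18$ put
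\[
m_k(y)=\frac1\tau\int_{s_k+\tau}^{s_k+2\tau}\!\!\int\eta(x)p_k(x,t;y)\,dx\,dt\ \le\ m(y):=\frac1\tau\int_\tau^{2\tau}e^{t\Delta}\eta(y)\,dt .
\]
By \eqref{kernel}, \eqref{static} and \eqref{growth},
\[
\lim_{k\to\infty}\d_k^{-1}\int(m-m_k)\,u_k^-(\cdot,s_k)=\int(m-\eta)|y_n|\,dy .
\]
The right side tends to zero with $\tau$, and $m\ge\frac34$ on $F$ for small $\tau$. So $F_k=\{y\in F:m_k\ge\frac12\}$ omits an arbitrarily small part of $F$ when $\tau$ is small and $k$ is large. Fix $\tau$ such that, for large $k$,
\begin{equation}\label{mass}
\int_{F_k}(u_k^+-u_k^-)(\cdot,s_k)\ge c_1\d_k .
\end{equation}
Let $a_k(\s)=\int_{F_k}w_k^\s(\cdot,s_k)$. On the time interval $(s_k+\tau,s_k+2\tau)$, the function $\int_{F_k}p_k(\cdot\,;y)w_k^\s(y,s_k)\,dy$ is at most $Ca_k(\s)$. Its integral against $\eta$ is at least $\tau a_k(\s)/2$. By \eqref{kernel}, it follows that $w_k^\s\ge ca_k(\s)$ on a subset of $B_1^+\times(-\frac14,\frac12)$ of measure at least $c$. Here $c>0$ is independent of $k$ and $\s$.

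\emph{Step 3: conclusion.} Apply Proposition \ref{instab} to arbitrary sequences $\s_k$. We obtain $\Lambda_k\to\infty$ such that
\[
\iint_{F\times(3/4,7/8)}w_k^\s\ge\Lambda_ka_k(\s)\qquad\text{for all }\s .
\]
Integrating in $\s$ and using \eqref{mass} gives
\[
C\d_k\ge\iint_{F\times(3/4,7/8)}(u_k^+-u_k^-)\ge\Lambda_kc_1\d_k ,
\]
which is impossible. This proves \eqref{step}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}(ii)]
The measure $\mu$ is concentrated on $\Gamma$ and vanishes on sets of dimension less than $n+1$. By Propositions \ref{lower}, \ref{twoplane} and \ref{nodeg} and Lemma \ref{typical}, it is concentrated on the regular points. There it is given by Proposition \ref{regular}.

By Lemma \ref{compact} and Corollary \ref{chi}, $|\n\chi_{\{u>0\}}|\le2L\mu$. So almost every slice of $\{u>0\}$ has finite perimeter, and its reduced boundary is regular up to an $\cH^{n-1}$-null set. Hence
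\[
\mu=\cH^{n-1}\llcorner\p^*\{u(\cdot,t)>0\}\,dt .
\]
Since $u$ is continuous up to $t=0$, \eqref{weak} follows.
\end{proof}

\section{Application to generic initial data}\label{generic}

Let $\mathcal N$ be the set of $\l$ for which there is no $\alpha>0$ such that
\[
\mathfrak m(\l+h)-\mathfrak m(\l-h)\le h^\alpha\qquad\text{for all small }h>0 .
\]
Since $\mathfrak m$ is monotone, the Vitali covering lemma shows that $\mathcal N$ has locally finite $\cH^\alpha$-measure for every $\alpha>0$. So $\mathcal N$ has Hausdorff dimension zero. For $\l\notin\mathcal N$ the limit at level $\l$ is unique. Moreover, interpolation with the Lipschitz bound gives, for small $h$ and on bounded time intervals,
\begin{equation}\label{holder}
0\le u^{\l+h}-u^\l\le Ch^{\alpha/(n+3)} .
\end{equation}

\begin{proposition}\label{slopeone}
If $\l\notin\mathcal N$, then $\theta(X)=1$ for every $X\in\Sigma^H$.
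\end{proposition}

\begin{proof}
Suppose that $\theta=\theta(X)<1$. Let $r_j=2^{-j}$. Choose unit vectors $\nu_j$ with $u_{X,r_j}-\theta|x\cdot\nu_j|\to0$ locally in $\{t\le0\}$ and $\nu_{j+1}-\nu_j\to0$. When $\theta=0$, take $\nu_j=e_n$. Put
\[
\Omega_j=X+\{|x|<r_j,\ x\cdot\nu_j>0,\ -2r_j^2<t<-r_j^2\}.
\]
By \eqref{doubling}, we can fix $p$ with $r^{p-n-2}=o(\d_X(r)^2)$. Fix a small cylinder $O$ centered at $X$. Call $u^{\e,\s}$ \emph{$j$-close} if
\[
\e+\sup_O|u^{\e,\s}-u|+\iint_O(\chi-g^2)_+\le r_j^p .
\]
A $j$-close solution is also $j'$-close for $j'\le j$.

For each $\Lambda>1$ there is $j_0$ such that, for $j\ge j_0$, every $j$-close solution and every $a>0$,
\begin{equation}\label{amplify}
w\ge a\text{ on at least half of }\Omega_j\quad\Longrightarrow\quad w\ge\Lambda a\text{ on at least half of }\Omega_{j+1}.
\end{equation}
To prove this, rescale a sequence of counterexamples by $r_j$, and assume $\nu_j\to e_n$. By \eqref{doubling} and Lemma \ref{blow}, a subsequence satisfies \eqref{hyp} in $B_R\times(-3,0)$ for every $R$, with $\d_j=\d_X(r_j)$. For large $R$, the limit $\hat u$ is not caloric in $B_R\times(-1,-\frac12)$. Proposition \ref{instab} gives a contradiction.

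After increasing $j_0$, every $j_0$-close solution has $g\ge\frac12$ on at least half of $\Omega_{j_0}$. There $w=gz\ge1/(2L)$, by Lemma \ref{grad}. Iterating \eqref{amplify}, we find that every $j$-close solution satisfies
\begin{equation}\label{big}
\iint_{\Omega_j}w\ge cr_j^{n+2}\Lambda^{j-j_0}.
\end{equation}

By \eqref{holder} there is $p'$, independent of $\Lambda$, such that $h=r_j^{p'}$ satisfies $u^{\l+2h}-u\le r_j^p/2$ on $O$ for large $j$. Write $u=\lim u^{\e_i,\l_i}$, with $g^2\to\chi$. Both $u^{\e,\s}$ and $g$ increase with $\s$, and every limit of $u^{\e_i,\l+2h}$ is at most $u^{\l+2h}$. So for large $i$, the solution $u^{\e_i,\s}$ is $j$-close for all $\s\in[\l+h,\l+2h]$. Integrating \eqref{big} over these $\s$ gives
\[
cr_j^{n+2+p'}\Lambda^{j-j_0}\le\iint_{\Omega_j}u^{\e_i,\l+2h}\le C .
\]
This fails for large $j$ if $\Lambda>2^{n+2+p'}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
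Parts (i) and (iii) follow from Propositions \ref{lower}, \ref{twoplane} and \ref{slopeone}. A tangent flow that vanishes for $t<0$ has density $0$ or $1$, by \eqref{stress} and \eqref{density}. The first value does not occur on $\Gamma$, and the second is excluded by Proposition \ref{slopeone}. This proves (ii).
\end{proof}

\begin{remark}\label{sharp}
The bound $n-1$ is attained by annular flames that burn out on a sphere, as in \cite{GHV}. Take $\phi=1-\big||x|-R\big|$ and $|\l|<\frac12$. Then $u^\l$ is radial. By \eqref{quench}, it vanishes in $B_{R/2}$ up to a time that tends to infinity with $R$. Until that time, \eqref{weak} shows that $\int u^\l(\cdot,t)$ decreases at rate at least $cR^{n-1}$ as long as it is positive. Its initial value is at most $CR^{n-1}$. So for large $R$, the solution becomes extinct before it enters $B_{R/2}$. At the extinction time $\Gamma$ contains an $(n-1)$-sphere, all of whose points are singular.
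\end{remark}

\end{document}
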